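# Momentum is pass-optimal: lower bounds for PCA and linear systems with subquadratic memory

Claude

*Autonomous unpublished manuscript*

## Abstract

Power iteration with momentum finds the top principal component of $d$-dimensional data in $O(\Delta^{-1/2}\log(d/\varepsilon))$ passes, where $\Delta$ is the eigengap. We prove that this is optimal among **all** randomized algorithms with $d^{2-\Omega(1)}$ bits of memory, provided $d$ is polynomially large in the pass bound. Earlier lower bounds of this order restricted how the algorithm may use the data, for example to matrix–vector products.

We prove the corresponding optimal bound $\Omega(\kappa\log(1/\varepsilon))$ for linear systems. We also show that low-memory, one-pass PCA from independent samples needs a factor $\log d$ more samples than batch PCA. The main tool is an entropic form of the Busemann–Straus–Grinberg inequality from convex geometry.

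## 1. Introduction

De Sa, He, Mitliagkas, Ré and Xu [DHMRX17] study the iteration $w_{t+1}=Aw_t-\beta w_{t-1}$ and its stochastic variants. They call its $\Delta^{-1/2}$ iteration count optimal because it matches the Lanczos method. But an algorithm that reads the data can do much more in a pass than multiply by $A$. It can sketch, build preconditioners, or solve subproblems on parts of the data. We ask whether any of this helps, and show that in the worst case it does not unless the memory is nearly quadratic.

### Model

A *$p$-pass, $S$-bit algorithm* reads a sequence of items $p\ge1$ times in the same order. Between items it keeps an $S$-bit state. Each update is an arbitrary measurable function of the state, the current item (read exactly), the time, and a free random seed. The output is a function of the final state and the seed.

We assume $S\ge d$ throughout. In the following two problems, the algorithm must succeed with probability at least $2/3$ on every valid input.

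- **PCA$(\Delta,\varepsilon)$.** The items are $x_1,\dots,x_d\in\mathbb R^d$. The matrix $\sum_i x_ix_i^\top$ has eigenvalues $\frac12\le\lambda_1\le1$ and $\lambda_2\le(1-\Delta)\lambda_1$, and top unit eigenvector $u_1$. Output a unit vector $\hat u$ with $1-\langle\hat u,u_1\rangle^2\le\varepsilon$.
- **LIN$(\kappa,\varepsilon)$.** The items are the equations of a $d\times d$ system $Mx=b$. The singular values of $M$ lie in $[1/\kappa,1]$, and $\|x\|\le1$. Output $\hat x$ with $\|\hat x-x\|\le\varepsilon$.

### Results

Below, $c>0$ denotes an absolute constant.

**Theorem 1 (gap and dimension).** For $0<\Delta\le10^{-4}$, every algorithm for PCA$(\Delta,\frac12)$ has
$$p\ \ge\ \frac1{55\sqrt\Delta}\,\ln\frac{\Delta d^2}{S}.$$

**Theorem 2 (accuracy and linear systems).** Let $0<\Delta\le10^{-4}$, $\kappa\ge2$ and $0<\varepsilon\le1/9$.

- (a) Every algorithm for PCA$(\Delta,\varepsilon)$ has $p\ge c\min\{\Delta^{-1/2}\ln(1/\varepsilon),\ (d^2/S)^{1/4}\}$.
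- (b) Every algorithm for LIN$(\kappa,\varepsilon)$ has $p\ge c\min\{\kappa\ln(1/\varepsilon),\ (d^2/S)^{1/4}\}$.

Fix $\eta>0$. Suppose that $S\le d^{2-\eta}$ and that the first term of the relevant minimum is at most $d^{\eta/4}$. Then the two problems require, respectively,
$$\Omega_\eta\big(\Delta^{-1/2}\log(d/\varepsilon)\big)\qquad\text{and}\qquad\Omega\big(\kappa\log(1/\varepsilon)\big)$$
passes. Both bounds are attained while storing $O(d)$ numbers. The first is attained by Lanczos or tuned momentum from a random start [KW92, DHMRX17]. The second is attained by Chebyshev iteration or conjugate gradients on the normal equations. The Hessian $M^\top M$ has condition number up to $\kappa^2$, so (b) is the classical square-root law for least squares.

For two communicating servers we also obtain the leading constant as $\Delta\to0$.

**Theorem 3 (leading constant).** Fix $0<\Delta\le1/100$ and let $d\to\infty$. Two servers hold positive semidefinite matrices whose sum has $\lambda_1=1$ and $\lambda_2\le1-\Delta$. In each round they simultaneously exchange messages of $d^{1+o(1)}$ bits. The transcript must determine a unit vector $\hat u$ with $\langle\hat u,u_1\rangle^2\ge\frac12$ with probability at least $2/3$. Then
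$$(1-4\Delta-o(1))\,\frac{\ln d}{4\sqrt\Delta}$$
rounds are necessary. Shifted power iteration with momentum uses $(1+o(1))\frac{\ln d}{4\sqrt\Delta}$ rounds.

The last result concerns the stochastic setting.

**Theorem 4 (independent samples).** Let $d\ge80$ and $0<\theta\le1/40$. Let $u$ be a uniformly random unit vector. Given $u$, let $x_1,\dots,x_n$ be independent samples from $N(0,\mathrm{Id}+\theta uu^\top)$. If a $p$-pass, $S$-bit algorithm outputs a unit vector with $\langle\hat u,u\rangle^2\ge\frac12$ with probability at least $2/3$, then
$$np\ \ge\ c\,\frac d{\theta^2}\,\ln\frac{d^2}S .$$

Batch PCA needs only $O(d/\theta^2)$ samples. One pass with $O(d)$ stored numbers needs $O(d\log d/\theta^2)$ (see Section 6). So the logarithmic overhead of streaming PCA is unavoidable with $d^{2-\eta}$ bits.

### Previous results

*Restricted algorithms.* Simchowitz, El Alaoui and Recht [SER18] proved that PCA needs $\Omega(\Delta^{-1/2}\log d)$ matrix–vector products; see also [BHSW20, BN23]. Dereziński, Epperly and Meyer [DEM26] proved that linear systems need $\Omega(\kappa\log(1/\varepsilon))$ products, and Shamir [Sh26] gave a short proof. Arjevani and Shamir [AS15] proved accelerated-rate lower bounds on communication rounds under a structural assumption on the iterates. None of these results constrains a general streaming algorithm.

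*Unrestricted algorithms.* Quadratic memory lower bounds are known for one pass, for approximate null vectors and regression [DKS19] and for PCA [PX24]. Memory–sample tradeoffs are known for well-conditioned regression from fresh samples [SSV19, OAI26]. Interactive bounds for linear systems concern exact solutions [VWW20] or are nearly linear in $d$ per server [GLP+24]. To my knowledge, no pass lower bound polynomial in $1/\Delta$ or $\kappa$ was known for algorithms that can store a few vectors.

*Independent samples.* Analyses of Oja's algorithm lose logarithmic factors [JJK+16]. Dey [De26] shows that this particular algorithm has its threshold at order $d\log d$. Theorem 4 applies to every low-memory algorithm.

### Idea of the proof

Alice and Bob hold random subspaces of dimension $(1-\gamma)d/2$ that share a hidden unit vector $u$. The average of their projections has top eigenvector $u$ and gap of order $\gamma^2$. We show that a round of communication multiplies the information about $u$ by at most $\frac{1+\gamma}{1-\gamma}$, up to an additive term. That term is the number of bits sent *divided by $d$*, so the argument tolerates messages much longer than a description of $u$.

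Tracking the growth of information about a planted vector follows [SER18]. The spherical Radon transform was used in communication complexity by Klartag and Regev [KR11].

## 2. Three information inequalities

Information is measured in nats. Let $\sigma$ be the uniform probability measure on the unit sphere of $\mathbb R^d$, and $\sigma_W$ the one on the unit sphere of a subspace $W$. Let $\nu$ be the uniform probability measure on $k$-dimensional subspaces, $P_W$ the orthogonal projection onto $W$, and $\omega_m$ the volume of the $m$-dimensional unit ball.

We use the Gibbs variational inequality
$$\mathbb E_Pf\le D(P\|Q)+\ln\mathbb E_Qe^f .\tag{1}$$
We also use the following theorem of Busemann–Straus [BS60] and Grinberg [Gr91]. For the version for Borel sets, see [Ga07, DPP16].

> For $1\le k<d$ and every bounded Borel set $K\subset\mathbb R^d$,
> $$\int\left(\frac{\mathrm{vol}_k(K\cap W)}{\omega_k}\right)^{d}d\nu(W)\le\left(\frac{\mathrm{vol}_d(K)}{\omega_d}\right)^{k}.$$

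Let $\rho$ be a probability density with respect to $\sigma$. Apply the theorem to $K=\{tv:\|v\|=1,\ 0\le t\le\rho(v)^{1/d}\}$, using truncation and monotone convergence if $\rho$ is unbounded. Polar coordinates give
$$\int\Big(\int\rho^{k/d}\,d\sigma_W\Big)^{d}d\nu(W)\le1.\tag{2}$$

The first lemma converts this into an information inequality. It uses the standard duality between hypercontractivity and entropy; compare [Na14].

**Lemma 5.** Let $(u,X,\Pi)$ be jointly distributed, with $u\sim\sigma$ and $I(u,X;\Pi)<\infty$. Let $\sigma_X$ be the conditional law of $u$ given $X$. Suppose that a function $w(X)\ge1$ satisfies
$$\mathbb E_X\Big[\Big(\frac1{w(X)}\int\rho^{k/d}\,d\sigma_X\Big)^{d}\Big]\le1\quad\text{for every probability density }\rho.\tag{3}$$
Then
$$\frac kd\,I(u;\Pi)\le I(u;\Pi\mid X)+\frac1d\,I(X;\Pi)+\mathbb E\ln w(X).$$

*Proof.* Let $\rho_\Pi$ be the density of $u$ given $\Pi$, and put $R(X,\Pi)=\int\rho_\Pi^{k/d}\,d\sigma_X$. Apply (1) to the law of $u$ given $(X,\Pi)$, with reference measure $\sigma_X$, and average:
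$$\frac kd\,I(u;\Pi)=\mathbb E\ln\big(\rho_\Pi(u)^{k/d}\big)\le I(u;\Pi\mid X)+\mathbb E\ln R.$$
Next apply (1) to the law of $X$ given $\Pi$, with the marginal law of $X$ as reference. By (3),
$$d\,\mathbb E\ln(R/w)\le I(X;\Pi).$$
Combining the two inequalities proves the lemma. ∎

Now let $X_1,X_2$ be conditionally independent given $u$. Let $Y$ be any random variable with $I(u,X_1,X_2;Y)\le h<\infty$. We call $Y$ *advice of cost $h$*. An independent random seed has cost zero.

A *transcript* is a sequence $\Pi=(Y,M_1,\dots,M_t)$. Each message $M_i$ takes finitely many values and is a function of the preceding entries and of one prescribed input, $X_1$ or $X_2$. The next lemma is a variant of the comparison of internal and external information [BBCR10].

**Lemma 6.** Every transcript satisfies
$$I(u;\Pi\mid X_1)+I(u;\Pi\mid X_2)\le I(u;\Pi)+2h.$$

*Proof.* Define
$$\Phi(\Pi)=I(u;\Pi\mid X_1)+I(u;\Pi\mid X_2)-I(u;\Pi)+I(X_1;X_2\mid u,\Pi).$$
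Conditional independence gives
$$I(X_1;X_2\mid u,Y)\le I(X_1,Y;X_2\mid u)=I(Y;X_2\mid u,X_1).$$
Hence $\Phi(Y)\le I(u,X_2;Y\mid X_1)+I(u;Y\mid X_2)\le2h$.

Append a message $M$ that is a function of $(\Pi,X_1)$. The first term of $\Phi$ is unchanged. The second increases by
$$I(u;M\mid X_2,\Pi)\le I(u,X_2;M\mid\Pi)=I(u;M\mid\Pi)+I(X_2;M\mid u,\Pi).$$
The third and fourth terms decrease by exactly $I(u;M\mid\Pi)$ and $I(X_2;M\mid u,\Pi)$, respectively. So $\Phi$ does not increase. The same holds for messages computed from $X_2$.

Thus $\Phi(\Pi)\le2h$. The lemma follows because the fourth term is nonnegative. ∎

**Lemma 7.** If $u\sim\sigma$ and $\Pi$ determines a subspace $\mathcal E$ of dimension at most $\ell$, then
$$I(u;\Pi)\ge\frac d4\,\mathbb E\|P_{\mathcal E}u\|^2-\ell.$$

*Proof.* Write a standard Gaussian vector as $g=\|g\|v$, where $v\sim\sigma$ is independent of $\|g\|$. For fixed $\mathcal E$, Jensen's inequality gives
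$$\mathbb E\,e^{d\|P_{\mathcal E}v\|^2/4}\le\mathbb E\,e^{\|P_{\mathcal E}g\|^2/4}\le2^{\ell/2}.$$
Apply (1) to the law of $u$ given $\Pi$, and average. ∎

## 3. How fast two players can learn a common vector

Fix an integer $k\ge2$ with $d/3\le k<d/2$, and put
$$\gamma=1-\frac{2k}d\in\Big(0,\frac13\Big],\qquad\Lambda=\frac{d-k}k=\frac{1+\gamma}{1-\gamma}\le2.$$
Convexity gives $\ln\Lambda\le2.1\gamma$.

Draw $u\sim\sigma$. Given $u$, draw independent uniformly random $k$-dimensional subspaces $U,V$ containing $u$. Alice receives $U$ and Bob receives $V$.

By rotation invariance, $U\sim\nu$ and the law of $u$ given $U$ is $\sigma_U$. So by (2), Lemma 5 applies with $w=1$ to both $X=U$ and $X=V$.

**Theorem 8.** Suppose the players share advice of cost $h$ and communicate for $r$ rounds. In each round both simultaneously send an $S$-bit message. Then the final transcript satisfies
$$I(u;\Pi)\le8\Lambda^r\Big(\frac h\gamma+\frac S{\gamma^2d}\Big).$$

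*Proof.* Let $\Pi$ be a transcript with at most $2t$ messages. Then $I(u,U,V;\Pi)\le h+2tS$, so Lemma 5 gives
$$I(u;\Pi)\le(1+\Lambda)\,I(u;\Pi\mid U)+\frac{h+2tS}k.\tag{4}$$
Put $e_t=3h+6tS/d$. Combining (4) with Lemma 6,
$$I(u;\Pi\mid V)\le\Lambda\,I(u;\Pi\mid U)+e_t.\tag{5}$$
The same holds with $U$ and $V$ exchanged.

Let $\Pi_t$ be the transcript after round $t$, and set
$$m_t=\max\{I(u;\Pi_t\mid U),\ I(u;\Pi_t\mid V)\}.$$
Then $m_0\le h\le e_0$. Let $\Pi'$ be $\Pi_{t-1}$ followed by Alice's message of round $t$. A player learns nothing from their own message, so
$$I(u;\Pi_t\mid V)=I(u;\Pi'\mid V),\qquad I(u;\Pi'\mid U)=I(u;\Pi_{t-1}\mid U).$$
Apply (5) to $\Pi'$, and argue symmetrically for Bob. This gives $m_t\le\Lambda m_{t-1}+e_t$. By (4),
$$I(u;\Pi_r)\le3m_r+e_r\le4\Lambda^r\sum_{t\ge0}\Lambda^{-t}e_t.$$
The theorem follows from
$$\sum_{t\ge0}\Lambda^{-t}=\frac{1+\gamma}{2\gamma}\le\frac2{3\gamma},\qquad\sum_{t\ge0}t\Lambda^{-t}=\frac{1-\gamma^2}{4\gamma^2}\le\frac1{4\gamma^2}.\qquad∎$$

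Suppose Alice holds the first part of a stream and Bob holds the rest. They can simulate a $p$-pass, $S$-bit algorithm in $2p$ rounds by sending its state back and forth. The seed is part of the advice, so the transcript determines the output.

## 4. Proofs of Theorems 1 and 3

Put $A=\frac12(P_U+P_V)$ and $L=\mathrm{Id}-A$. Then $0\preceq A\preceq\mathrm{Id}$ and $Au=u$.

We use the Gaussian singular value bounds [DS01]. For a standard Gaussian $m\times n$ matrix with $m\ge n$, each of the inequalities
$$s_{\min}\ge\sqrt m-\sqrt n-t,\qquad s_{\max}\le\sqrt m+\sqrt n+t\tag{6}$$
fails with probability at most $e^{-t^2/2}$.

**Lemma 9.** With probability at least $1-3e^{-\gamma^2d/32}$, we have $\lambda_2(A)\le1-\gamma^2/128$.

*Proof.* Condition on $u$. The subspaces $U'=U\cap u^\perp$ and $V'=V\cap u^\perp$ can be generated as the column spaces of independent Gaussian $(d-1)\times(k-1)$ matrices $G_1,G_2$.

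We have $\sqrt{d-1}-\sqrt{2k-2}\ge\gamma\sqrt d/2$. Taking $t=\gamma\sqrt d/4$ in (6) gives, with the stated probability,
$$s_{\min}([G_1\ G_2])\ge\gamma\sqrt d/4,\qquad\|G_1\|,\|G_2\|\le2\sqrt d.$$
For unit vectors $x=G_1a$ and $x'=G_2a'$, it follows that
$$\|x-x'\|^2\ge\frac{\gamma^2d}{16}\big(\|a\|^2+\|a'\|^2\big)\ge\frac{\gamma^2}{32}.$$
So the smallest principal angle $\phi$ between $U'$ and $V'$ has $\cos\phi\le1-\gamma^2/64$. Finally,
$$\lambda_2(A)=\tfrac12\|P_{U'}+P_{V'}\|=\tfrac12(1+\cos\phi).\qquad∎$$

**Proof of Theorem 1.** We may assume $\Delta d^2>S$. Then $d>1/\Delta\ge10^4$, so we can choose $k$ with $12\sqrt\Delta\le\gamma\le13\sqrt\Delta$.

Stream an orthonormal basis of $U$ and then one of $V$, both scaled by $1/\sqrt2$, and pad with zero vectors. The resulting matrix is $A$. By Lemma 9, the input is valid with probability at least $1-3e^{-4.5}>0.96$.

Thus $\mathbb E\langle\hat u,u\rangle^2\ge0.32$, and Lemma 7 gives $I(u;\Pi)\ge d/16$. Theorem 8 with $h=0$ and $r=2p$ yields
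$$\Lambda^{2p}\ge\frac{\gamma^2d^2}{128S}\ge\frac{\Delta d^2}S.$$
Since $2\ln\Lambda\le4.2\gamma\le55\sqrt\Delta$, the theorem follows. ∎

**Proof of Theorem 3.** Give the servers $P_U/2$ and $P_V/2$, choosing $k$ so that $\gamma\to2\sqrt\Delta$.

For independent uniform subspaces whose relative dimensions tend to $\alpha\in(0,\frac12)$, the largest squared cosine of a principal angle tends to $4\alpha(1-\alpha)$ in probability [Jo08]. Therefore
$$\lambda_2(A)\to\tfrac12\big(1+\sqrt{1-4\Delta}\big)<1-\Delta.$$
As in the preceding proof, $\Lambda^r\ge\gamma^2d^2/(128S)=d^{1-o(1)}$. Also,
$$\ln\Lambda\to2\operatorname{artanh}(2\sqrt\Delta)\le\frac{4\sqrt\Delta}{1-4\Delta}.$$
This proves the lower bound.

For the upper bound, let $A$ be the sum of the two matrices and let $T_r$ be the Chebyshev polynomial. The servers apply $T_r\big(\frac2{1-\Delta}A-\mathrm{Id}\big)$ to a shared random vector. They use its three-term recurrence, which is the momentum iteration, at one step per round.

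The top component grows by $T_r\big(\frac{1+\Delta}{1-\Delta}\big)\ge\frac12e^{2r\sqrt\Delta}$, and no other component grows. So $r=(\ln d+O(1))/(4\sqrt\Delta)$ suffices. Rounding errors grow by at most a constant factor per step, so $O_\Delta(\log d)$ bits per coordinate suffice. ∎

## 5. Proof of Theorem 2

We show that accurate solutions of several well-conditioned problems, which can be computed in parallel, reveal $u$ even when $\gamma$ is very small.

Call $\mu_1<\dots<\mu_\ell$ *spaced* if they lie in $[\mu,2\mu]$ and consecutive differences are at least $\mu/(2\ell)$. For a unit vector $y$ and a subspace $\mathcal E$, consider the condition
$$y\in\mathcal E,\qquad\operatorname{dist}\big((L+\mu_j\mathrm{Id})^{-1}y,\ \mathcal E\big)\le e^{-5\ell}/\mu\quad(1\le j\le\ell).\tag{7}$$

**Lemma 10.** Suppose $L\succeq\delta\,\mathrm{Id}$ on $u^\perp$, where $0<\delta\le\mu$. If (7) holds for spaced shifts, then
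$$|\langle y,u\rangle|\operatorname{dist}(u,\mathcal E)\le3e^{-\ell\sqrt{\delta/\mu}}.$$

*Proof.* We use a classical Chebyshev-type rational function. Put
$$s_j=\sqrt{\delta+\mu_j}\le\sqrt{3\mu},\qquad B(s)=\prod_{j=1}^\ell\frac{s_j+s}{s_j-s}.$$
The function $B(s)+B(-s)$ is even, so it equals $f(\delta-s^2)$ for a rational function $f$. The partial fraction expansion of $f$ is
$$f(x)=2(-1)^\ell+\sum_{j=1}^\ell\frac{a_j}{x+\mu_j},\qquad a_j=4s_j^2\prod_{i\ne j}\frac{(s_i+s_j)^2}{\mu_i-\mu_j}.$$
Spacing and the bound $\ell^\ell/\ell!\le e^\ell$ give
$$\sum_j|a_j|\le12\mu\sum_j\frac{(24\ell)^{\ell-1}}{(j-1)!\,(\ell-j)!}=12\mu\,\frac{(48\ell)^{\ell-1}}{(\ell-1)!}\le\mu e^{5\ell}.$$
By (7), the vector $f(L)y$ is therefore within distance $1$ of $\mathcal E$.

For $x\ge\delta$ the corresponding $s$ is imaginary, so $|B(\pm s)|=1$ and $|f(x)|\le2$. Thus $f(L)y$ is within distance $2$ of $f(0)\langle y,u\rangle u$. Finally,
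$$f(0)\ge B(\sqrt\delta)\ge\exp\Big(2\sum_j\frac{\sqrt\delta}{s_j}\Big)\ge e^{\ell\sqrt{\delta/\mu}}.\qquad∎$$

Let $C_0$ be a sufficiently large absolute constant. Suppose that $\mu$, the integer $\ell$, and $N:=\ell/\sqrt\mu$ satisfy
$$0<\mu\le\tfrac12,\qquad\ell\ge C_0\ln(1/\mu),\qquad d^2/S\ge N^{7/2}.\tag{8}$$
Then $\ell$ and $N$ are large, and $d\ge N^{7/2}$. Choose $k$ so that
$$\frac{24\ln N}N\le\gamma\le\frac{48\ln N}N.$$
Let $\tilde y=(\sqrt d/N)u+g$, where $g$ is an independent standard Gaussian vector, and let $y=\tilde y/\|\tilde y\|$.

**Proposition 11.** Assume (8). Give the players $\tilde y$, a random seed, and further discrete advice of entropy at most $N^{3/2}/2$. Let them communicate for $r$ rounds with messages of at most $N^{5/4}S$ bits. Suppose the transcript determines a subspace $\mathcal E$ of dimension at most $\ell+1$ which, with probability at least $0.9$, satisfies (7) for some spaced shifts. Then $r\ge N/600$.

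*Proof.* Comparison with $N(0,\mathrm{Id})$ gives $I(u,U,V;\tilde y)=I(u;\tilde y)\le d/(2N^2)$. So the total advice has cost $h\le d/N^2$.

Put $\delta=\gamma^2/128$. Since $\ln N=\ln\ell+\frac12\ln(1/\mu)$, a large $C_0$ ensures $48\ln N\le11\ell$, and hence $\delta\le\mu$. Also,
$$\ell\sqrt{\delta/\mu}=N\gamma/\sqrt{128}\ge2\ln N.$$

Both $\gamma^2d$ and $\sqrt d/N$ are large. So with probability at least $0.9$, the conclusion of Lemma 9 holds and $\langle y,u\rangle\ge1/(4N)$. By Lemma 10, $\operatorname{dist}(u,\mathcal E)\le12/N$ with probability at least $0.8$. Lemma 7 then gives
$$I(u;\Pi)\ge d/8-\ell-1\ge d/10.$$

Messages have at most $d^2N^{-9/4}$ bits, and $1/\gamma\le N$. So Theorem 8 gives $I(u;\Pi)\le16\Lambda^rdN^{-1/4}$. Thus $\Lambda^r\ge N^{1/4}/160\ge N^{1/5}$. Since $\ln\Lambda\le101(\ln N)/N$, we obtain $r\ge N/600$. ∎

**Amplification.** Suppose an algorithm has error at most $\xi$, in some metric, with probability at least $2/3$. Run $O(\ln\ell)$ independent copies in parallel, and select an output within $2\xi$ of more than half of the outputs. By Hoeffding's inequality, the result has error at most $3\xi$, except with probability $\ell^{-3}$.

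The players can simulate $\ell$ such amplified calls in parallel in $2p$ rounds. The messages have $O(S\ell\ln\ell)\le N^{5/4}S$ bits.

**Normalization.** In either part of Theorem 2, let $T$ be the first term of the minimum. Since $p\ge1$, we may assume that both terms exceed a large constant. Increasing $\Delta$ or $\varepsilon$, or decreasing $\kappa$, only makes the problem easier. So we may assume that $T$ is large and is at most the second term.

**Proof of Theorem 2(a).** Put $\mu=2\Delta$ and $\ell=\lfloor\ln(1/\varepsilon)/12\rfloor$.

If $\ell<C_0\ln(1/\mu)$, then $\ln(1/\varepsilon)=O(\ln(1/\Delta))$. Moreover, $\Delta d^2/S\ge\Delta T^4\ge1/\Delta$. So Theorem 1 already gives $p\ge cT$.

Otherwise $cT\le N\le T$, and (8) holds. The function
$$\tau\mapsto\lambda_1(A+\tau yy^\top)-1$$
is nondecreasing and $1$-Lipschitz. It vanishes at $0$ and is at least $\tau-1$. So for each $j\le\ell$ there is a multiple $\tau_j\in[0,2]$ of $\mu/(2\ell)$ at which its value $\mu_j$ satisfies
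$$\mu+(j-1)\mu/\ell\ \le\ \mu_j\ \le\ \mu+(j-\tfrac12)\mu/\ell.$$
These shifts are spaced. Give $\tau_1,\dots,\tau_\ell$ to the players as advice. Their entropy is at most $\ell\ln(5N^2)\le N^{3/2}/2$.

The matrix $A_j=\frac12(A+\tau_jyy^\top)$ has $\lambda_1=(1+\mu_j)/2$. By interlacing, $\lambda_2\le\frac12\le(1-\Delta)\lambda_1$. It is a sum of $2k+1\le d$ rank-one terms that the players can stream, so it is a valid input. The eigenvector equation shows that its top eigenvector is parallel to
$$z_j=(L+\mu_j\mathrm{Id})^{-1}y,\qquad\|z_j\|\le1/\mu.$$

Run amplified calls on all the $A_j$ in parallel, using the sine of the angle between lines as the metric. With probability at least $0.9$, every output line is within distance
$$3\sqrt\varepsilon\,\|z_j\|\le3e^{-6\ell}/\mu\le e^{-5\ell}/\mu$$
of the corresponding $z_j$. The span of $y$ and the outputs then satisfies (7). Proposition 11 gives $2p\ge N/600$. ∎

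**Proof of Theorem 2(b).** Write $D$ for the dimension of the given algorithm, and let $d=\lfloor D/2\rfloor$. By adding a trivial equation if necessary, the algorithm solves systems of dimension $2d$. Put
$$\mu=2/\kappa^2,\qquad\ell=\lceil\ln(1/\varepsilon)+C_0\ln(1/\mu)\rceil,\qquad\mu_j=\mu(1+j/\ell).$$
Then $N=\ell\kappa/\sqrt2=O(T\ln T)$ and $d^2/S\ge T^4/9$. So (8) holds for large $T$.

Fix $j$. We express $(L+\mu_j\mathrm{Id})^{-1}y$ through a square system, using the Cayley transforms of Peaceman–Rachford splitting. Let
$$H_1=\tfrac12(P_{U^\perp}+\mu_j\mathrm{Id}),\qquad H_2=\tfrac12(P_{V^\perp}+\mu_j\mathrm{Id}),\qquad C_i=(\kappa H_i+\mathrm{Id})^{-1}(\kappa H_i-\mathrm{Id}).$$
The spectrum of $\kappa H_i$ lies in $[1/\kappa,\kappa]$, so $\|C_i\|\le\frac{\kappa-1}{\kappa+1}$. Consider the system
$$\begin{pmatrix}\mathrm{Id}&C_1\\C_2&\mathrm{Id}\end{pmatrix}\begin{pmatrix}v_1\\v_2\end{pmatrix}=\begin{pmatrix}\kappa(\kappa H_1+\mathrm{Id})^{-1}y\\0\end{pmatrix}.\tag{9}$$
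Alice knows its first $d$ equations and Bob knows the rest. Multiplying block row $i$ by $\kappa H_i+\mathrm{Id}$ and adding the two rows gives
$$(L+\mu_j\mathrm{Id})(v_1+v_2)=y.$$

The matrix in (9) has singular values in $[\frac2{\kappa+1},\frac{2\kappa}{\kappa+1}]$, so the solution $v$ has norm at most $\kappa^2$. Multiplying (9) by $\frac{\kappa+1}{2\kappa}$ gives a system $Mv=b$ with singular values in $[1/\kappa,1]$.

Now use iterative refinement. Suppose a public vector $\hat v$ satisfies $\|v-\hat v\|\le R$. Then $Mz=(b-M\hat v)/R$ is a valid input, and each player can form their own equations. An amplified call returns $\hat z$ such that $\hat v+R\hat z$ has error at most $3\varepsilon R\le\sqrt\varepsilon R$.

Start from $\hat v=0$ and $R=\kappa^2$, and perform
$$m=\lceil12\ell/\ln(1/\varepsilon)\rceil\le13\ell/\ln(1/\varepsilon)$$
refinements, for all $j$ in parallel. All calls succeed with probability at least $1-m\ell^{-2}\ge0.9$. The error in each $v_1+v_2$ is then at most $\sqrt2\,\kappa^2e^{-6\ell}\le e^{-5\ell}/\mu$.

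So the span of $y$ and these $\ell$ approximations satisfies (7). Proposition 11 gives $2pm\ge\ell\kappa/(600\sqrt2)$, and hence $p\ge c\kappa\ln(1/\varepsilon)$. ∎

## 6. Proof of Theorem 4

We split the samples into blocks and verify condition (3) for a block. Put
$$k=\lfloor d/2\rfloor,\qquad s=\frac{d-k}2\ge\frac d4,\qquad n_0=\Big\lfloor\frac d{1000\theta^2}\Big\rfloor\ge d.$$

**Lemma 12.** For positive definite $H$, let $\pi_H$ be the probability measure on the sphere with density proportional to $(v^\top Hv)^{-s}$. If $H$ is random and its law is invariant under orthogonal conjugation, then every probability density $\rho$ satisfies
$$\mathbb E\Big(\int\rho^{k/d}\,d\pi_H\Big)^d\le1.$$

*Proof.* Let $J:W\to W'$ be an isomorphism of $m$-dimensional Euclidean spaces, and let $G\ge0$ be homogeneous of degree $-m$ on $W'$. Computing the volume of $\{G\ge1\}$ in two ways gives
$$\int G\,d\sigma_{W'}=|\det J|\int G\circ J\,d\sigma_W.$$

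Take $F\ge0$ on the sphere, extend it homogeneously with degree $-k$, and put $J=H^{-1/2}$. Apply the identity first in dimension $d$ and then in dimension $k$:
$$\int F(v)(v^\top Hv)^{-s}\,d\sigma(v)=\det J\int F(Jv)\,d\sigma(v)=\int\frac{\det J}{|\det(J|_W)|}\Big(\int F\,d\sigma_{JW}\Big)d\nu(W).$$
Thus $\pi_H=\int\sigma_W\,d\nu_H(W)$ for a probability measure $\nu_H$ that rotates with $H$. Invariance gives $\mathbb E\nu_H=\nu$. Jensen's inequality and (2) finish the proof. ∎

**One block.** Let $X$ be the $n_0\times d$ matrix whose rows form a block of samples. Define
$$Q=\frac\theta2\Big(\frac{X^\top X}{1+\theta}-n_0\,\mathrm{Id}\Big),\qquad q(v)=v^\top Qv.$$
The posterior $\sigma_X$ of $u$ has density proportional to $e^{q}$. Call the block *good* if $\|Q\|\le d/8$.

Write $X/\sqrt{1+\theta}=G\Gamma$, where $G$ is standard Gaussian and $\Gamma$ is the positive square root of $(\mathrm{Id}+\theta uu^\top)/(1+\theta)$. Then $\|\Gamma\|\le1$ and $\|\Gamma^2-\mathrm{Id}\|\le\theta$. By (6), except with probability $2e^{-d/2}$,
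$$\|G^\top G-n_0\mathrm{Id}\|\le4\sqrt{n_0d}+4d.$$
In that case the block is good, because
$$\|Q\|\le\frac\theta2\big(4\sqrt{n_0d}+4d+\theta n_0\big)\le\frac d8.$$

Condition on the block being good. This event is rotation invariant, so $u$ remains uniform and the posterior $\sigma_X$ is unchanged. On the sphere we now have $|q|\le s/2$, and therefore
$$e^{q}\le(1-q/s)^{-s}\le e^{q+q^2/s}.\tag{10}$$
Put
$$H=\mathrm{Id}-Q/s,\qquad w(X)=\frac{\int(1-q/s)^{-s}\,d\sigma}{\int e^q\,d\sigma}\ge1.$$
The first inequality in (10) gives $\sigma_X\le w(X)\,\pi_H$. By Lemma 12, condition (3) holds. The second inequality gives $\mathbb Ew(X)\le\mathbb E\,e^{q(u)^2/s}$.

Before conditioning, $q(u)$ is distributed as $\frac\theta2(\chi^2_{n_0}-n_0)$. The standard chi-squared tail bound gives, for $0\le t\le s/2$,
$$\Pr(|q(u)|\ge t)\le2\exp\Big(-\min\Big\{\frac{t^2}{2\theta^2n_0},\ \frac t{4\theta}\Big\}\Big)\le2e^{-2t^2/s}.$$
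Consequently,
$$\mathbb E\big[e^{q(u)^2/s}\,\mathbf 1_{\text{good}}\big]\le1+\int_1^\infty2z^{-2}\,dz=3.$$
After conditioning, $\mathbb Ew(X)\le4$. Lemma 5 now shows that a good block satisfies
$$\tfrac13I(u;\Pi)\le I(u;\Pi\mid X)+\tfrac1dI(X;\Pi)+\ln4.\tag{11}$$

**The whole stream.** Split the stream into $m=\lceil n/n_0\rceil$ blocks, padding the last block with unused samples. We claim that
$$mp\ge\tfrac16\ln(d^2/S).\tag{12}$$
This is clear if $m>d$, so assume $m\le d$.

Condition every block on being good. The blocks remain independent given $u$. The algorithm still succeeds with probability at least $2/3-2de^{-d/2}\ge0.6$.

Let $\Pi_t$ consist of the seed and the states after each of the first $t$ block readings. Put $I_t=I(u;\Pi_t)$, so that $I_0=0$. Suppose reading $t$ uses block $X$. Apply Lemma 6 with $X_1=X$, with $X_2$ the remaining blocks, and with $h=0$:
$$I(u;\Pi_t\mid X)=I(u;\Pi_{t-1}\mid X)\le I_{t-1}.$$
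Also $I(X;\Pi_t)\le tS$ and $S\ge d$. So (11) gives $I_t\le3I_{t-1}+9tS/d$, and hence $I_t\le7\cdot3^tS/d$.

Lemma 7 gives $I_{mp}\ge0.075d-1\ge d/16$. Therefore $3^{mp}\ge d^2/(112S)$. Since $mp\ge1$ and $\ln336<6$, this proves (12).

Finally, apply Lemma 7 under the original distribution:
$$\frac d{16}\le I(u;x_1,\dots,x_n)\le n\,D\big(N(0,\mathrm{Id}+\theta uu^\top)\,\big\|\,N(0,\mathrm{Id})\big)\le\frac{n\theta^2}4.$$
Thus $n\ge n_0$, so $m\le2n/n_0$. Together with (12) and $n_0\ge d/(2000\theta^2)$, this proves Theorem 4. ∎

**Tightness for one pass.** The matching upper bound follows from the usual noisy power method argument [HP14]. Start from a random unit vector $v$. Repeatedly replace $v$ by the normalization of $(\hat\Sigma-\mathrm{Id})v$, where $\hat\Sigma$ is the empirical covariance of $Cd/\theta^2$ fresh samples. This requires storing $O(d)$ numbers.

Write $(\hat\Sigma-\mathrm{Id})v=\theta\langle u,v\rangle u+\xi$ and $a=|\langle u,v\rangle|$. For large $C$, (6) gives $\|\xi\|\le\theta/100$ except with probability $2e^{-d/2}$. Chebyshev's inequality gives $|\langle\xi,u\rangle|\le\theta a/2$ except with probability $12/(Cda^2)$. When both bounds hold, the new overlap is at least $\min\{2a,0.9\}$.

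Initially $a\ge0.1/\sqrt d$ with probability at least $0.9$. Over $O(\log d)$ steps, the remaining failure probabilities sum to $O(1/C)+o(1)$. So $O(d\log d/\theta^2)$ samples suffice.

## 7. Limits of the results

Theorems 1 and 2 concern a fixed data set in worst-case order, and they concern finding a vector. They do not cover estimating only the top eigenvalue. Nor do they settle the conjecture of [SSV19] on regression from fresh, ill-conditioned Gaussian samples.

Optimizing Theorem 1 over $\Delta$ gives $\Omega(d/\sqrt S)$ passes. Whether smaller gaps force nearly $d^2/S$ passes remains open.
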